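\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\mc}{\mathcal}
\newcommand{\D}{\mathbb{D}}
\renewcommand{\bar}{\overline}

\begin{document}
\title[The square-free Erd\H{o}s discrepancy problem]{Logarithmic lower bounds in the square-free Erd\H{o}s discrepancy problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Klurman, Mangerel, Pohoata and Ter\"av\"ainen, and independently Aymone, proved that $M_g(x)=\sum_{n\le x}\mu^2(n)g(n)$ is unbounded for every multiplicative $g:\mathbb N\to\{-1,1\}$. We obtain rates of growth that hold for all multiplicative $g$ with values on the unit circle.

First, we show that $\max_{y\le x}|M_g(y)|\gg \log x/\log\log x$, uniformly in $g$ and $x\ge3$. Secondly, we show that $M_g(x)=\Omega(\log x)$, even in mean square. The main new input is a Type II estimate for shifted products in which one variable may be as short as a power of $\log x$. We prove it using the matrix Chernoff inequality.
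\end{abstract}
\maketitle

\section{Introduction}
Multiplicativity limits the cancellation in the partial sums of a sequence with values on the unit circle $S^1$. The best-known instance comes from Tao's solution \cite{Tao} of the Erd\H{o}s discrepancy problem: a completely multiplicative $g:\mathbb N\to S^1$ has unbounded partial sums. This paper concerns the sums
\[M_g(x)=\sum_{n\le x}\mu^2(n)g(n)\]
for multiplicative $g$. Klurman, Mangerel, Pohoata and Ter\"av\"ainen \cite[Theorem 1.1]{KMPT}, and independently Aymone \cite{Aym}, proved that $M_g$ is unbounded when $g$ takes the values $\pm1$. Neither proof gives a rate. The bound $M_g(x)=\Omega(x^{1/4-\varepsilon})$ is proved in \cite{KMPT} when $g$ agrees with a real character at all but finitely many primes, but we know of no earlier rate valid for every $g$. For the original discrepancy problem, McNamara \cite{McN} obtained a small power of $\log\log x$.

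Our first result holds at every scale.

\begin{theorem}[Uniform square-free discrepancy]\label{thm1}
There is an absolute constant $c>0$ such that, for every multiplicative $g:\mathbb N\to S^1$ and every $x\ge3$,
\[\max_{y\le x}|M_g(y)|\ge c\,\frac{\log x}{\log\log x}.\]
\end{theorem}

Along a sequence of scales we can remove the factor $\log\log x$ and replace the maximum by an average.

\begin{theorem}[Logarithmic growth in mean square]\label{thm2}
There is an absolute constant $c>0$ such that, for every multiplicative $g:\mathbb N\to S^1$,
\[\limsup_{x\to\infty}\frac1{x(\log x)^2}\int_0^x|M_g(y)|^2\,dy\ge c.\]
In particular, $M_g(x)=\Omega(\log x)$.
\end{theorem}

The mean square bound fails without the factor $\mu^2$, even for completely multiplicative functions. If $g(p)=(\frac p3)$ for $p\ne3$ and $g(3)=-1$, then $\sum_{m\le n}g(m)$ is the alternating count of the ternary digits of $n$ equal to $1$. Its mean square up to $x$ is $O(\log x)$.

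\begin{remark}
Aymone \cite{Aym} conjectured that $M_g(x)=\Omega(x^{1/4-\varepsilon})$ for all $\pm1$-valued $g$. We do not settle this, and we prove no upper bounds. There is a heuristic reason why our argument stops at $\log x$. An interval of length $H$ near $x$ contains about $H/\log x$ primes, where $g$ is unconstrained. These can offset a fluctuation of size $\sqrt H$ once $\sqrt H$ exceeds $\log x$.
\end{remark}

\subsection{Proof ideas}
Put $f=\mu^2g$. We construct a test function $\Theta$ that correlates with $f$, while its shifts by $0<|h|\le H$ do not. This forces sums of $f$ over intervals of length $H$ to have size $\sqrt H$. To reach $H\asymp(\log x)^2$ we need much larger savings than the general two-point estimates of \cite{HR,Pil,TT} provide. We therefore apply a bilinear estimate (Proposition~\ref{bil}) to all integers with a prime factor between a power of $\log x$ and nearly $\sqrt x$. The remaining integers are essentially small multiples of primes, and we show that they contribute no more than the primes alone could.

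The bilinear estimate follows the plan of the determinant method of OpenAI \cite{OAI}, as developed by L\"u, Wang and Wu (see \cite{Lic}), Lichtman \cite{Lic} and Hughes \cite{Hug}. The determinant equation, the division into major and minor arcs, the padding by auxiliary primes and the removal of non-Diophantine vertices all belong to that method, which builds on \cite{HR,Pil}. The results in \cite{Lic,Hug} concern fixed shifts and a M\"obius or prime-type factor. We need growing shifts, arbitrary coefficients and a very short variable, so we give a full proof. In it, a random submatrix inequality in the spirit of \cite{RV} replaces the counting of closed paths.

This reduces both theorems to pretentious $f$. For Theorem~\ref{thm1} we then use a quantitative variant of the rotation trick of \cite{KMPT}, in which squares of primes delete the terms pointing in the wrong direction. For Theorem~\ref{thm2}, a second test function shows that $f$ is pretentious with a power saving. The Fourier coefficients of $f$ then give a contradiction.

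\subsection{Notation}
Throughout, $f=\mu^2g$ and $M=M_g$. We write $n\sim N$ for $N<n\le2N$, and $e(\theta)=e^{2\pi i\theta}$. Arithmetic functions vanish off $\mathbb N$, and $\|\cdot\|$ denotes the $\ell^2$ norm or the operator norm. A \emph{twisted character} is a function $\psi(n)=\chi(n)n^{it}$ with $\chi$ primitive, possibly of conductor $1$. The pretentious distance
\[\D(f,\psi;X,X')=\Big(\sum_{X<p\le X'}\frac{1-\operatorname{Re}f(p)\bar\psi(p)}p\Big)^{1/2}\]
satisfies the triangle inequality.

We fix integers $K,C_1,C_2$, each sufficiently large in terms of the preceding ones. For a large parameter $L$ put
\[R=L^K,\qquad z=L^{C_2},\qquad Y=\exp(L^{1/2}),\qquad y=\exp(L/(\log L)^2).\]
Let $Q$ be the product of the primes in $(L^{1/20},L^{1/10}]$, and let $\mc U$ be the set of divisors of $Q$ with exactly $K$ prime factors. Let $\mc L$ be the set of primes in $(L^{C_1},L^{2C_1}]$. Implied constants may depend on $K,C_1,C_2$, but exponents in $R^{O(1)}$ do not. We use Siegel's theorem, so the constants are ineffective.

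\section{A bilinear estimate}
In this section $L\le\log x\le3L$.

\begin{prop}[Type II estimate]\label{bil}
Let $x=U\Lambda NV$ with $x^{1/5}\le N\le x^{1/2}$. Let $\gamma,\lambda,\nu,\delta$ be $1$-bounded sequences supported respectively on $u\in\mc U$ with $u\sim U$, on $\ell\in\mc L$ with $\ell\sim\Lambda$, on primes $p\sim N$, and on $v\sim V$. Suppose that
\begin{equation}\label{sw}
\sum_{v\equiv c\ (q)}\delta(v)v^{it}\ll V/z\qquad(q\le z,\ c\in\mathbb Z,\ |t|\le x^{4/3}),
\end{equation}
and put $\Theta=\gamma*\lambda*\nu*\delta$. Let $z/2\le B\le x^{1/2}/Y$, and let $\beta$ be $1$-bounded and supported on primes $b\sim B$. Then for all integers $0<|h|\le L^5$,
\[\sum_a\Big|\sum_b\bar\beta(b)\Theta(ab+h)\Big|^2\ll xBL^{-60}.\]
\end{prop}

\subsection{Two tools}

\begin{lemma}[Large values]\label{hm}
There is an absolute $\eta>0$ with the following property. Let $\mc T\subset[-x^{1.01},x^{1.01}]$ be $1$-separated with $|\mc T|\le x^\eta$, and let $c_n\ll1$ be supported on $n\asymp Z$. If $x^{1/10}\le Z\le x$, then $\sum_{t\in\mc T}|\sum_nc_nn^{it}|^2\ll LZ^2$. If $x^{0.99}\le Z\le x$, then
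\[\sum_{t\in\mc T}\sum_\chi\Big|\sum_nc_n\chi(n)n^{it}\Big|^2\ll LZ^2,\]
where $\chi$ runs over the primitive characters of conductor at most $2x^{1/10}$.
\end{lemma}

\begin{proof}
This is the Hal\'asz--Montgomery argument. By duality it suffices to bound the row sums of $|\sum_{n\asymp Z}\chi\bar{\chi'}(n)n^{i(t-t')}|$ by $O(LZ)$. Without characters, van der Corput's estimates \cite[Chapter 8]{IK} bound an entry by $O(Z/(1+|t-t'|)+Z^{1-c})$ with $c>0$ absolute. With characters, split $n$ into residue classes. Use partial summation if $|t-t'|\le x^{1/2}$ and the second derivative test otherwise. Each of the $O(x^{1/5+\eta})$ entries of a row is then $\ll1_{\chi=\chi'}Z/(1+|t-t'|)+x^{3/4}$.
\end{proof}

\begin{lemma}[Random submatrices]\label{rand}
Let $\mathsf A$ have at most $Q^3$ rows and columns. Suppose that each row and column has a \emph{class} $(\ell,r)$, with $\ell\in\mc L$, $\ell\sim\Lambda$ and $r\in\mathbb Z/\ell\mathbb Z$, and that no $\ell$ occurs for both a row and a column. Let $\mathsf a_1$ be the largest norm of a restriction of $\mathsf A$ to one class of rows or one class of columns. Let $\mathsf a_2$ be the largest norm of a restriction to one class of each.

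Choose residues $r_\ell$ independently and uniformly, and keep only the classes $(\ell,r_\ell)$. With probability at least $1-Q^42^{-L}$, the resulting matrix has norm
\[\ll\Lambda^{-1}\|\mathsf A\|+(L/\Lambda)^{1/2}\mathsf a_1+L\mathsf a_2.\]
\end{lemma}

\begin{proof}
By the matrix Chernoff inequality \cite[Theorem 1.1]{Tro}, independent positive semidefinite $n\times n$ matrices $Z_i$ of norm at most $\mathsf r$ satisfy $\|\sum Z_i\|\le6\|\sum\mathbb EZ_i\|+L\mathsf r$ with probability at least $1-n2^{-L}$. Let $X_{\ell,r}$ project onto a class of rows, and put $X=\sum_\ell X_{\ell,r_\ell}$. For a fixed matrix $\mathsf B$, the choice $Z_\ell=\mathsf B^*X_{\ell,r_\ell}\mathsf B$ gives
\[\|X\mathsf B\|^2\le6\Lambda^{-1}\|\mathsf B\|^2+L\max_{\ell,r}\|X_{\ell,r}\mathsf B\|^2.\]
Apply the analogous bound for the column projection $X'$ to $\mathsf A$ and to the $O(\Lambda^2)$ matrices $X_{\ell,r}\mathsf A$. Then condition on $X'$ and take $\mathsf B=\mathsf AX'$.
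\end{proof}

\subsection{Reduction to a determinant equation}
Put $W=U\Lambda$ and
\[\alpha(a)=\frac1B\sum_b\bar\beta(b)\Theta(ab+h),\qquad\sigma=\frac Bx\sum_a|\alpha(a)|^2,\qquad G=\alpha*\beta.\]
We must show that $\sigma\ll L^{-60}$. The sequence $\alpha$ is supported on $a\asymp x/B$, and $\Theta$, $\alpha$ and $|\alpha|*|\beta|$ are all $O(R)$.

\begin{lemma}[A Type I estimate]\label{typeI}
Let $q\le R^2$, and put
\[\mathbf A(t)=\frac Bx\sum_{a\equiv c\ (q)}\alpha(a)a^{it},\qquad\mathbf B(t)=\frac1B\sum_{b\equiv c'\ (q)}\beta(b)b^{it}.\]
If $\mc T\subset[-xR^4,xR^4]$ is $1$-separated and $|\mc T|\le x^\eta$, then $\sum_{t\in\mc T}|\mathbf A(t)\mathbf B(t)|^2\ll R^{O(1)}/\Lambda$.
\end{lemma}

\begin{proof}
We have
\[\mathbf A(t)=\frac1x\sum_b\bar\beta(b)b^{-it}\sum_{\substack{m\equiv h\ (b)\\m\equiv h+bc\ (q)}}\Theta(m)m^{it}(1-h/m)^{it}.\]
By Mellin inversion, on the support of $\Theta$ the last factor is an integral of $m^{i\tau}$ against a density $\ll R^{O(1)}/(1+\tau^2)$. The range $|\tau|>x$ is negligible. By Minkowski's inequality we may therefore drop this factor, after shifting $t$ in $m^{it}$ by a fixed $|\tau|\le x$.

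Split $u\ell$, $p$ and $v$ into classes modulo $q$, at a cost $R^{O(1)}$, and detect $m\equiv h\ (b)$ by characters. This replaces $|\mathbf A(t)|$ by
\[\frac1B\sum_{b\sim B\text{ prime}}\ \sum_{\chi\ (b)}|\mathbf W\mathbf N\mathbf V(\chi,t+\tau)|,\]
where $\mathbf W,\mathbf N,\mathbf V$ are the sums of $\gamma*\lambda$, $\nu$, $\delta$ against $\chi(n)n^{i(t+\tau)}$ over these classes, divided by $W,N,V$.

For principal $\chi$, \eqref{sw} gives $\mathbf V\ll1/z$, and $\mathbf N$ is independent of $b$ up to $O(1/N)$. By Lemma~\ref{hm}, these terms contribute $O(L/z^2)$ to the required sum.

By Cauchy--Schwarz and the large sieve for $\mathbf W$, the other terms total $O((S(t)/W)^{1/2})$, where $S(t)=\sum_b\sum_{\chi\ne\chi_0}|\mathbf N\mathbf V|^2$. If $B\le x^{1/10}$, Lemma~\ref{hm} gives $\sum_tS(t)\ll L$. Otherwise it gives $\sum_t|\mathbf B(t)|^2\ll L$, and $S(t)\ll1$ by the large sieve since $B^2\le NV$. In both cases the contribution is $O(L/W)$.
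\end{proof}

Since $x\sigma=\sum_nG(n)\bar\Theta(n+h)$ and $\nu*\delta\ll1$, Cauchy--Schwarz gives
\[\sigma^2\ll\frac1{xW}\sum_v\Big|\sum_{u,\ell}\bar\gamma(u)\bar\lambda(\ell)G(u\ell v-h)\Big|^2.\]
For $w\asymp W$ and any $a$, there are $O(|h|B/W)$ values $b\sim B$ with $w\mid ab+h$. Hence $\sum_v|G(wv-h)|^2\ll L^6\sigma x/W$. On expanding the square, the $O(W^2L^{-70})$ tuples with $\ell=\ell'$ or $(u,u')>L^{70}$ therefore contribute $O(\sigma L^{-64})$.

For the other tuples, fix $e_0=(u,u')\le L^{70}$ and divide $u,u'$ by it. From now on $U$ and $W$ denote $U/e_0$ and $W/e_0$, so that $L^{K/30}\le U\le L^{K/10}$. The numbers $w=u\ell$ and $w'=u'\ell'$ are coprime to each other and to $e_0$. Thus
\[\sum_vG(e_0w'v-h)\bar G(e_0wv-h)=\sum_{w(n+h)=w'(n'+h)}1_{e_0\mid n+h}\,G(n)\bar G(n').\]
We remove the condition $e_0\mid n+h$ by splitting both factors of $n$ into classes modulo $e_0$. We remove $\ell\ne\ell'$ by writing $1_{\ell\ne\ell'}=4\,\mathbb P(\ell\in\mc L_1,\ell'\in\mc L_2)$ for a random partition $\mc L_1\sqcup\mc L_2$ of $\{\ell\in\mc L:\ell\sim\Lambda\}$. This leaves $O(L^{210})$ sums $\Sigma(1_{\{0\}})$, where
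\[\Sigma(\kappa)=\sum_{u,u'\sim U}c_{u,u'}\sum_{\ell\in\mc L_1,\,\ell'\in\mc L_2}\lambda(\ell)\bar\lambda(\ell')\sum_{n,n'}(\alpha_1*\beta_1)(n)\bar G(n')\,\kappa\big(w(n+h)-w'(n'+h)\big).\]
Here $\alpha_1,\beta_1$ are restrictions of $\alpha,\beta$ to classes modulo $e_0$, and $c_{u,u'}$ is $1$-bounded and supported on coprime divisors of $Q$ with at most $K$ prime factors each. As $K$ is large, Proposition~\ref{bil} follows once we prove
\begin{equation}\label{goal}
\Sigma(1_{\{0\}})\ll xW(\sigma L^3U^{-1/2}+R^{-1}).
\end{equation}

Fix a smooth $\phi$ supported on $[-1,1]$ with $\int\phi=1$. Put $J=\Lambda/R^2$ and
\[\kappa_1(j)=\frac1J\phi\Big(\frac jJ\Big)\sum_{q\le R}\sum_{\substack{c\ (q)\\(c,q)=1}}e(cj/q),\qquad\kappa_2=1_{\{0\}}-\kappa_1.\]
Then $\kappa_1\ll R^4/\Lambda$ and $\sum_j|\kappa_1(j)|\ll R^2$. By Poisson summation, $\widehat\kappa_2(\theta)=\sum_j\kappa_2(j)e(-j\theta)$ equals $1-\sum\widehat\phi(J(\theta-c/q))$, the sum being over all rationals with denominator at most $R$. Consequently
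\begin{equation}\label{kap}
\widehat\kappa_2(\theta)\ll1,\qquad\widehat\kappa_2(\theta)\ll1/R\quad\text{if }|\theta-c/q|\le R/\Lambda\text{ with }q\le R.
\end{equation}

\subsection{The major arcs}
\begin{lemma}\label{major}
We have $\Sigma(\kappa_1)\ll xW/R$.
\end{lemma}

\begin{proof}
Fix $u,u',q$, and the classes modulo $q$ of $\ell,\ell',n'$ and of both factors of $n$. There are $R^{O(1)}$ choices, and we may now replace $\kappa_1(j)$ by $J^{-1}\phi(j/J)$.

Put $s=\log(wn/w'n')$, so that $j=w'n'(e^s-1)+h(w-w')$. Split the ranges of $\ell,\ell',n'$ into intervals of relative length $R^{-D_1}$. On each resulting box, replace $\phi(j/J)$ by $\phi(Ts+s_0)$, where $T\asymp UR^2x$ and $s_0$ are the values of $w'n'/J$ and $h(w-w')/J$ at a fixed point of the box. Both weights vanish unless $s\ll|h|/x$, which leaves $O(|h|)$ values of $n'$ for each $(\ell,\ell',n)$. They differ by $R^{O(1)-D_1}$. The total error is $x\Lambda R^{O(1)-D_1}$, which is acceptable for a large absolute constant $D_1$.

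By Fourier inversion, each of the $R^{O(1)}$ boxes contributes
\[\ll x\Lambda\int_{\mathbb R}|\widehat\phi(t/2\pi T)|\,|\mathbf L(t)\mathbf A(t)\mathbf B(t)\mathbf G(t)|\,dt.\]
Here $\mathbf A,\mathbf B$ are as in Lemma~\ref{typeI}, and $\mathbf L(t)=\Lambda^{-1}\sum\lambda(\ell)\ell^{it}$ and $\mathbf G(t)=x^{-1}\sum G(n')n'^{\,it}$ are summed over the chosen ranges. The mean value theorem gives
\[\int_{-T'}^{T'}(|\mathbf{AB}|^2+|\mathbf G|^2)\,dt\ll R^{O(1)}(1+T'/x).\]
So we may discard the $t$ with $|t|>xR^4$ or $|\mathbf L(t)|\le R^{-D_2}$, for a large absolute constant $D_2$.

By \cite[Lemma 8]{MR}, the number of $1$-separated $|t|\le T'$ with $|\mathbf L(t)|\ge1/Z$ is
\[\ll Z^2\exp\big(O(\log T'\,\log(Z\log T')/\log\Lambda)\big).\]
Since $C_1$ is large in terms of $K$, the remaining $t$ lie in at most $x^\eta$ unit intervals. By Cauchy--Schwarz and Lemma~\ref{typeI}, they contribute $x\Lambda^{1/2}R^{O(1)}$, which is acceptable.
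\end{proof}

\subsection{The minor arcs}
Call $(m,b)$ \emph{good} if $b\sim B$ is prime and there is no $(i,j)\ne(0,0)$ with
\[mi\equiv j\ (b),\qquad|i|\le B\Lambda^{-2/3},\qquad|j|\le\Lambda^{1/3}.\]
For each $b$ there are $O(B\Lambda^{-1/3})$ bad classes $m$ modulo $b$, including $0$. In $\Sigma(\kappa_2)$ write $n=ab'$ and $n'=a'b$.

We first discard the terms for which $(\ell a,b)$ is bad. Fix $w,w'$ and the argument $j$ of $\kappa_2$. Then $wab'-w'a'b=j'$, where $j'=j-h(w-w')$ satisfies $|j'|<B$.

If $j'\ne0$, then $b\ne b'$, and $b$ and the class of $\ell a$ modulo $b$ determine $b'$. This leaves $O(B^2\Lambda^{-1/3})$ pairs $(b,b')$. For each pair, $a$ lies in one class modulo $w'b$, so there are $O(x\Lambda^{-1/3}/W)$ terms. If $j'=0$, there are $O(x/W)$ pairs $(n,n')$, and $\kappa_2(j)\ll R^4/\Lambda$ because $j\ne0$. The discarded terms therefore total $O(R^{O(1)}xW\Lambda^{-1/3})=O(xW/R)$. We likewise discard the terms with $(\ell'a',b')$ bad, and call the remaining sum $\Sigma'$.

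Define a matrix $\mathsf K$ as follows. Its rows are the tuples $(d,\ell,m,b)$ with $d\mid Q$, $\ell\in\mc L_1$, $m\in\mathbb Z$ and $(m,b)$ good. Its columns $(d',\ell',m',b')$ are defined in the same way with $\ell'\in\mc L_2$. If $d/d'=u/u'$ in lowest terms, the entry is
\[2^{\omega(uu')}c_{u,u'}\,\kappa_2(j),\qquad j=umb'-u'm'b+h(u\ell-u'\ell').\]
A row has \emph{position} $dm/b$ and \emph{class} $(\ell,dmb^{-1}\bmod\ell)$, and similarly for columns. Each ratio $u/u'$ arises from $2^{\omega(Q)-\omega(uu')}$ pairs $(d,d')$, so
\begin{equation}\label{form}
2^{\omega(Q)}\Sigma'=\mathbf a^{T}\mathsf K\mathbf a',\qquad\|\mathbf a\|^2,\|\mathbf a'\|^2\ll2^{\omega(Q)}\Lambda x\sigma.
\end{equation}
Here $\mathbf a$ and $\mathbf a'$ have entries $\lambda(\ell)\alpha_1(m/\ell)\bar\beta(b)$ and $\bar\lambda(\ell')\bar\alpha(m'/\ell')\beta_1(b')$. Both are supported on classes with residue $0$.

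\begin{lemma}[Three norm bounds]\label{norms}
In the notation of Lemma~\ref{rand}, the matrix $\mathsf K$ satisfies $\|\mathsf K\|\ll\Lambda$, $\mathsf a_1^2\ll L^5U\Lambda$ and $\mathsf a_2\ll1$.
\end{lemma}

\begin{proof}
Write $\mathsf K=\mathsf K_0-\mathsf K_1$ according to $\kappa_2=1_{\{0\}}-\kappa_1$, and put $\varepsilon=\Lambda^{-2/3}/R$. We use the following standard lattice point count. If a lattice of covolume $\mathsf V$ has no non-zero point in $[-\varepsilon B,\varepsilon B]\times[-\varepsilon\Lambda,\varepsilon\Lambda]$, then each of its cosets meets a $B\times\Lambda$ box in $O(B\Lambda/\mathsf V+1/\varepsilon)$ points. Fix a row $(d,\ell,m,b)$.

(a) \emph{This row of $\mathsf K_0$ has $O(L^5U\Lambda)$ non-zero entries.} Fix $u,u'$. The equation $j=0$ forces $(u',m)\mid h$, and puts $(b',\ell')$ in a coset of the lattice $\{(i,i'):umi\equiv hu'i'\ (u'b)\}$. This lattice has covolume $u'b/(u',m)\gg UB/|h|$. Goodness, applied to $(ui,hu'i')$, excludes short vectors. So there are $O(|h|\Lambda/U)$ solutions.

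(b) \emph{It has at most one non-zero entry in each class $(\ell',r')$.} Reducing $j=0$ modulo $\ell'$ gives $r'\equiv db^{-1}(m+h\ell b'^{-1})$. Thus the class determines $b'$ modulo $\ell'$. For two entries with data $(u_i,u_i',b_i')$, write $b_1'-b_2'=\ell'c$. Reducing both equations modulo $b$ gives
\[mu_1u_2c\equiv h(u_1'u_2-u_2'u_1)\pmod b,\qquad|c|\le B/\Lambda.\]
By goodness, $c=0$ and $u_1/u_1'=u_2/u_2'$. So the two entries coincide.

(c) \emph{This row of $\mathsf K_1$ has absolute sum $O(R^3\Lambda)$, and $O(\Lambda^{-1/4})$ in each class.} The first claim holds because $(u,u',\ell',j)$ determines $b'$ modulo $b$. For the second, fix $u,u'$ and the class. The points $(b',umb'-u'm'b)$ lie in a $B\times\Lambda$ box and in a lattice of covolume $u'b\ell'$, which has no short vectors by goodness. So the sum is $\ll U^2\varepsilon^{-1}R^4/\Lambda\ll\Lambda^{-1/4}$.

The same statements hold for columns, and Schur's test gives the bounds for $\mathsf a_1$ and $\mathsf a_2$.

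To bound $\|\mathsf K\|$, fix $u,u'$. The corresponding part of $\mathsf K$ is a direct sum over $(d,d')$, so we may fix these too. Put $P=(um,b)$ and $P'=(u'm',b')$. Then $j=\det(P,P')+hu\ell-hu'\ell'$. For a non-zero entry, $um/b$ and $u'm'/b'$ differ by at most $J_1/B^2$, where $J_1\asymp|h|W$. It therefore suffices to treat a block in which all these ratios lie in an interval of length $3J_1/B^2$.

Let $P_0$ come from a row of the block. All $P,P'$ of the block lie in the parallelogram
\[\{Z\in\mathbb R^2:|Z_2|\le2B,\ |\det(P_0,Z)|\le12J_1\},\]
of area $\asymp J_1$. By goodness of that row, its first minimum with respect to $\mathbb Z^2$ is at least $\varepsilon$. In a reduced basis of $\mathbb Z^2$, its lattice points thus have coordinates $|n_i|\le N_i$, where $N_1N_2\asymp J_1$ and $1\le N_i\ll1/\varepsilon$. In this basis $\det(P,P')=\pm(n_1n_2'-n_2n_1')$.

The matrix $\mathsf E_\theta=(e(\theta\det(P,P')))$ is therefore a submatrix of a tensor product of two matrices of the form $(e(\pm\theta n_1n_2))$. Choose a reduced fraction $c/q$ with $q\le\Lambda/R$ and $|\theta-c/q|\le R/(q\Lambda)$. Vinogradov's bilinear estimate \cite[Chapter 13]{IK}, applied to each factor, gives
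\[\|\mathsf E_\theta\|\ll L(N_1N_2/q+N_1+N_2+q).\]
Combining this with \eqref{kap}, we get $|\widehat\kappa_2(\theta)|\,\|\mathsf E_\theta\|\ll LJ_1/R$ for every $\theta$.

For a vector $\mathbf v(\ell,P)$ put $\mathbf v_\theta(P)=\sum_\ell\mathbf v(\ell,P)e(\theta hu\ell)$. Since $h\ne0$, Parseval's identity gives $\int_0^1\|\mathbf v_\theta\|^2d\theta=\|\mathbf v\|^2$. Inserting $\kappa_2(j)=\int_0^1\widehat\kappa_2(\theta)e(j\theta)\,d\theta$, we conclude that the block has norm $O(LJ_1/R)$. Summing over $u,u'$ gives $\|\mathsf K\|\ll L^6U^3\Lambda/R\ll\Lambda$.
\end{proof}

\begin{proof}[Completion of the proof of Proposition~\ref{bil}]
Put $I_0=Q^2/B^2$. The row and column of a non-zero entry have positions differing by at most $I_0$. For real $\xi$, let $\mathsf K_\xi$ be the submatrix with row positions in $[\xi,\xi+I_0)$ and column positions in $[\xi-I_0,\xi+2I_0)$. It has at most $Q^3$ rows and columns, because distinct fractions $m/b$ are $(2B)^{-2}$-separated. Let $\mathsf K_\xi^0$ be its restriction to the classes with residue $0$.

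For $s\in\mathbb Z$, the maps $m\mapsto m+sbQ/d$ and $m'\mapsto m'+sb'Q/d'$ preserve goodness and all entries of $\mathsf K$. They add $Qs$ to every position and every residue. So $\mathsf K^0_{\xi+Qs}$ is the restriction of $\mathsf K_\xi$ to the classes $(\ell,-Qs)$.

We compare these residues with independent uniform ones. For the latter, Lemmas~\ref{rand} and~\ref{norms} bound the norm by some $N_0\asymp L^3U^{1/2}$ with probability at least $1-Q^42^{-L}$, and the norm is always at most $Q^4$. Let $k=\lceil L^{1/5}\rceil$. For a restriction $\mathsf A$ of $\mathsf K_\xi$, the trace of $(\mathsf A\mathsf A^*)^k$ is a sum of at most $Q^{6k}$ terms. Each is a fixed number of size $O(1)^k$ times the indicator that certain residues take prescribed values. If $s$ is uniform on $\lfloor Y\rfloor$ consecutive integers, the probability of such an event differs by $O(1/Y)$ from its value in the independent model, by the Chinese remainder theorem.

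Since $k\log Q\ll L^{3/10}$, the mean of the trace over $s$ is $O(Q^3N_0^{2k})$. By Markov's inequality, the set of $\xi$ with $\|\mathsf K^0_\xi\|>2N_0$ has relative measure $O(Q^34^{-k})$ in any interval of length at least $QY$.

Now $\mathbf a^T\mathsf K\mathbf a'=I_0^{-1}\int\mathbf a^T\mathsf K^0_\xi\mathbf a'\,d\xi$, with the vectors restricted to the relevant indices. Only $|\xi|\le xI_0$ contribute, and $xI_0\ge QY$ because $B\le x^{1/2}/Y$. The exceptional $\xi$ contribute $O(Q^{O(1)}4^{-k}x)=O(x)$. The others contribute $O(N_0\|\mathbf a\|\|\mathbf a'\|)$, by Cauchy--Schwarz. By \eqref{form}, $\Sigma'\ll L^3U^{1/2}\Lambda x\sigma+x$. With Lemma~\ref{major}, this proves \eqref{goal}.
\end{proof}

\section{Reduction to pretentious functions}\label{red}
In this section $L\le\log x\le2L$ and $\Delta(x)^2=x^{-1}\int_0^{20x}|M(\xi)|^2d\xi$. Our aim is the following.

\begin{prop}[Small partial sums force pretentiousness]\label{pret}
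There are absolute constants $c_0,K_0>0$ with the following property. If $L$ is large and $\Delta(x)\le c_0L$, then $\D(f,\psi;z,x)^2\le K_0$ for some twisted character $\psi$ with conductor at most $z$ and $|t|\le x^2$.
\end{prop}

\subsection{Test functions}
Let $\mc W$ be the set of $w=u\ell p$ with $u\in\mc U$, $\ell\in\mc L$ and $p\in(x^{1/4},x^{1/3}]$ prime. Put $V_w=x/(U\Lambda N)$, where $U,\Lambda,N$ are the powers of two with $u\sim U$, $\ell\sim\Lambda$, $p\sim N$. By Mertens' theorem, $\sum_wV_w\asymp x$.

Let $\rho$ be the indicator of the integers with no prime factor up to $z$. Suppose that $\delta_0=\rho\delta_0$ is bounded on $[1,2x]$, and that
\begin{equation}\label{bal}
\sum_{v\le X}\delta_0(v)\bar{\chi'}(v)v^{-i\tau}\ll X/z^2\qquad(x^{1/3}\le X\le2x,\ |\tau|\le x^{3/2})
\end{equation}
for all primitive $\chi'$ of conductor at most $z$. Put $\delta(sv)=f(s)\delta_0(v)$ when $s$ is $z$-smooth and $\rho(v)=1$. A \emph{test function} is a function
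\[\Theta(m)=\sum_{w\in\mc W}\gamma(w)\delta(m/w)1_{m/w\sim V_w},\]
where $\gamma$ is multiplicative and $1$-bounded. It is supported on $(x,16x]$ and satisfies $\Theta(m)\ll D(m)$, where
\[D(m)=(1+\#\{p\mid m:L^{1/20}<p\le z\})^{K+1},\qquad\sum_{m\le X}D(m)^2\ll X.\]

For $x^{1/2}\le V\le x$, the restriction of $\delta$ to $(V,2V]$ satisfies the bound in \eqref{sw} for all $|t|\le x^{3/2}$. Indeed, the terms with $s>x^{1/6}$ are negligible by Rankin's trick. For each smaller $s$ we expand the congruence in characters and use \eqref{bal}, noting that $\sum1/s\ll\log z$.

Let $\mc B$ be the set of primes in $(z,x^{1/2}/Y]$. Call $G$ \emph{bilinear} if $G=\sum_B\alpha_B*\beta_B$, where $B$ runs over powers of two, $\alpha_B\ll D$, and $\beta_B$ is $1$-bounded and supported on $b\in\mc B$ with $b\sim B$. For an integer $r\le L$, the function $\Theta(\cdot/r)$ is a sum of $O(L^2)$ convolutions to which Proposition~\ref{bil} applies at scale $rx$, with $\delta(\cdot/r)$ in place of $\delta$. Hence for bilinear $G$,
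\begin{equation}\label{corr}
\sum_nG(n)\bar\Theta((n+h)/r)\ll xL^{-20}\qquad(r\le L,\ 0<|h|\le L^5).
\end{equation}
Note that each $\Theta(\cdot/r')$ is itself bilinear, with $b=p$.

Let $L\le H\le L^3$. Fix a smooth real function $k$ supported on $[-1,1]$ with $k(0)=1$, and put
\[\Psi(\xi)=\sum_m\Theta(m)k((\xi-m)/H).\]

\begin{lemma}[Short sums of a test function]\label{ms}
Let $r$ run over the primes $r\sim P$, where $1\le P\le L/2$, or let $r=P=1$. If $c_r\ll1$, then $\int|\sum_rc_r\Psi(r\xi)|^2d\xi\ll xH$. The same holds with $k'$ in place of $k$.
\end{lemma}

\begin{proof}
Expand the square. For fixed $r,r'$, the coefficient of $\Theta(m)\bar\Theta(m')$ is $O(H/P)$, depends only on $h=r'm-rm'$, and vanishes unless $|h|\le4PH$. The terms with $h\ne0$ are negligible by \eqref{corr}. Those with $h=0$ and $r=r'$ contribute $O(xH)$. If $h=0$ and $r\ne r'$, then $m=rn$ and $m'=r'n$. These terms contribute $\ll P^2(H/P)\sum_{n\ll x/P}D(n)^2\ll xH$.
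\end{proof}

In particular, partial summation and Cauchy--Schwarz give
\begin{equation}\label{upper}
\sum_nf(n)\bar\Psi(n)=-\int M(\xi)\bar{\Psi'}(\xi)\,d\xi\ll x\Delta(x)/\sqrt H.
\end{equation}

Let $\mc E$ be the set of integers with no prime factor in $\mc B$. Let $L_0$ be the largest power of two not exceeding $L^{1/2}$. Let $r(n)$ be the largest prime factor of $n$ up to $L_0$, with $r(n)=1$ if there is none.

\begin{lemma}[The non-zero shifts]\label{shift}
Let $F=f$, or $F=f-f'$ with $f'$ a $1$-bounded multiplicative function that agrees with $f$ on the $z$-smooth numbers. Put
\[\theta=\frac Lx\sum_{n\le20x,\ n\in\mc E}\frac{|F(n)|}{r(n)}.\]
Then $\theta\ll1$, and
\[\sum_nF(n)\big(\bar\Psi(n)-\bar\Theta(n)\big)\ll x\Big(\frac{\theta^{1/8}\sqrt H}L+L^{-1/3}\Big).\]
\end{lemma}

\begin{proof}
By Ramar\'e's identity, $f(n)1_{n\notin\mc E}$ equals the bounded bilinear function
\[\sum_{ab=n,\ b\in\mc B}\frac{f(a)f(b)}{1+\#\{p\in\mc B:p\mid a\}},\]
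except at the $O(x/z)$ integers $n\le20x$ divisible by some $b^2$ with $b\in\mc B$. The same is true of $f'$. By \eqref{corr}, the integers $n\notin\mc E$ contribute $O(x/L)$. The sieve gives $|\mc E\cap[1,20x]|\ll x\log z/L$, so $\sum_{\mc E}|\Theta|\ll xL^{-1/3}$. It remains to bound $\sum_{\mc E}F\bar\Psi$.

For $P\in\{\frac12,1,2,4,\dots,L_0/2\}$, let $\mc E_P=\{n\in\mc E:r(n)\le2P\}$. Its elements have no prime factor in $(2P,L_0]\cup(z,x^{1/3}]$, so it has density $O(\log(4P)/L)$ in $[1,20x]$. This proves $\theta\ll1$.

Given $1\le d\le4P^2$, cover $[0,18x/d]$ by consecutive intervals $I$ of length $H/d$. Put $N(I)=\sum_{I\cap\mc E_P}|F|$ and $\mathsf n=H\log(4P)/(dL)$. The upper bound sieve for pairs and triples shows that the mean of $N(I)^j$ is $O(\mathsf n^j+\mathsf n)$ for $j\le3$, since the singular series are bounded on average over the shifts. By the definition of $\theta$, the mean of $N(I)$ is also $O(\mathsf nP^3\theta)$. Interpolating between the first and third moments when $\mathsf n\ge1$, we get in all cases
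\begin{equation}\label{NI}
\Big(\sum_IN(I)^2\Big)^{1/2}\ll(x/H)^{1/2}\big(\mathsf n(P^3\theta)^{1/8}+\mathsf n^{1/2}\big).
\end{equation}

For $P\ge1$, Ramar\'e's identity shows that the $n\in\mc E$ with $r(n)\sim P$ contribute exactly
\[\sum_{m\in\mc E_P}\frac{F(m)}{1+\#\{p\sim P:p\mid m\}}\sum_{\substack{r\sim P\text{ prime}\\r\nmid m}}f(r)\bar\Psi(rm).\]
First ignore the condition $r\nmid m$, and call the inner sum $Z(m)$. Take $d=P$. By Lemma~\ref{ms},
\[\sum_I\sup_I|Z|^2\ll\frac PH\int|Z|^2+\frac HP\int|Z'|^2\ll Px.\]
By \eqref{NI} and Cauchy--Schwarz, the contribution is
\begin{equation}\label{block}
\ll x\Big(\frac{\log4P}{P^{1/8}}\cdot\frac{\theta^{1/8}\sqrt H}L+\Big(\frac{\log4P}L\Big)^{1/2}\Big).
\end{equation}
The terms with $r\mid m$ total at most $\sum_{r\sim P}\sum_{n\in\mc E_P}|F(n)\Psi(r^2n)|$. For each $r$ take $d=r^2$, so that $\sum_I\sup_I|\Psi(r^2\xi)|^2\ll x$. Summing over $r$ gives \eqref{block} again. The integers with $r(n)=1$ are treated directly in the same way, with $P=\frac12$ and $d=1$. Summing over $P$ finishes the proof.
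\end{proof}

\subsection{Twisted sums}
Let $A$ be fixed, let $\chi$ be a character of modulus $q\le L^A$, and let $|t|\le e^{AL}$. Siegel's theorem and the Vinogradov--Korobov zero-free region (see \cite{Kha}) give the standard estimate
\begin{equation}\label{pnt}
\sum_{p\le X}\chi(p)p^{it}\log p=1_{\chi\text{ principal}}\frac{X^{1+it}}{1+it}+O_A(XL^{-A})\qquad(\exp(L^{3/4})\le X\le e^{AL}).
\end{equation}
By partial summation, twisted characters $\psi,\psi'$ with parameters in these ranges satisfy, for large $L$,
\begin{equation}\label{rep}
\D(\psi,\psi';\exp(L^{3/4}),e^L)\ll1\quad\Longrightarrow\quad\chi=\chi'\ \text{ and }\ t-t'\ll1/L.
\end{equation}

\begin{lemma}\label{tw}
Let $\chi,t$ be as in \eqref{pnt}. Let $\phi$ be $1$-bounded and multiplicative, with $\phi(p^j)=\chi(p^j)$ for $p>y$. For $x^{1/4}\le X\le2x$,
\[\sum_{v\le X}\phi(v)v^{it}=1_{\chi\text{ principal}}\frac{X^{1+it}}{1+it}\prod_{p\le y}\Big(\Big(1-\frac1p\Big)\sum_{j\ge0}\frac{\phi(p^j)}{p^j}\Big)+O_A(XL^{-A}).\]
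\end{lemma}

\begin{proof}
The Dirichlet series of $\phi$ is $L(s,\chi)$ times an Euler product over $p\le y$, and this product is $L^{O(1)}$ for $\operatorname{Re}s\ge1-1/\log y$. The bound for the Hurwitz zeta function in \cite[Theorem 1]{For} gives $L(\sigma+i\tau,\chi)\ll q|\tau|^{5(1-\sigma)^{3/2}}\log|\tau|$ for $1/2\le\sigma\le1$ and $|\tau|\ge3$. Apply Perron's formula with height a large power of $L$, and move the contour to $\operatorname{Re}s=1-1/\log y$. On the new contour the series is $L^{O(A)}$, and $X^{-1/\log y}\le\exp(-(\log L)^2/4)$. The pole gives the main term, which is negligible if the pole lies outside the contour.
\end{proof}

\subsection{Proof of Proposition~\ref{pret}}
Suppose that $\D(f,\psi;z,x)^2>K_0$ for all $\psi$ in the stated range. We subtract from a weighted copy of $f$ its structured part, which we control by a triple convolution as in the proof of Hal\'asz's theorem in \cite{GHS}.

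Let $\mc Q$ be the set of primes in $(x^{1/20},x^{1/10}]$, and put $\Gamma=(f1_{\mc Q})*(f1_{\mc Q})*(f\rho)$. This is bounded on $[1,2x]$. Below, $\chi$ runs over the primitive characters of conductor at most $z$, and $s=1+1/L+it$ with $|t|\le x^2$. Put $\mathbf P_\chi(t)=\sum_{p\in\mc Q}f(p)\bar\chi(p)p^{-s}$ and $\mathsf v=\prod_{p\le z}(1-1/p)$. Then
\[\widehat\Gamma_\chi(t):=\sum_v\frac{\Gamma(v)\bar\chi(v)}{v^s}=\mathbf P_\chi(t)^2\prod_{p>z}\Big(1+\frac{f(p)\bar\chi(p)}{p^s}\Big)\ll\mathsf vLe^{-K_0}|\mathbf P_\chi(t)|^2.\]
Let $\mc X_\chi=\{|t|\le x^2:|\mathbf P_\chi(t)|>z^{-2}\}$. The mean value theorem for $\mathbf P_\chi^{40}$ shows that $\mc X_\chi$ has measure $O(z^{160})$.

Let $k_0\ge0$ be smooth, supported on $[1/30,1]$ and equal to $1$ on $[1/20,1/5]$. By \eqref{pnt},
\[\sum_p\frac{k_0(\log p/L)}p\chi\bar{\chi'}(p)p^{i(t-t')}\ll_A\frac{1_{\chi=\chi'}}{(1+L|t-t'|)^2}+L^{-A}.\]
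Duality and Schur's test, with $A$ large, now give $\sum_\chi\int_{\mc X_\chi}|\mathbf P_\chi|^2\ll1/L$. Therefore
\[\Gamma^\sharp(v):=\frac{\rho(v)}{2\pi\mathsf v}\sum_\chi\int_{\mc X_\chi}\widehat\Gamma_\chi(t)\chi(v)v^{s-1}dt\ll e^{-K_0}\qquad(v\le2x).\]

We check \eqref{bal} for $\delta_0=\Gamma-\Gamma^\sharp$. By Perron's formula,
\[\sum_{v\le X}\Gamma(v)\bar{\chi'}(v)v^{-i\tau}=\frac1{2\pi}\int_{|t|\le x^2}\widehat\Gamma_{\chi'}(t)\frac{X^{s-i\tau}}{s-i\tau}\,dt+O(L^{O(1)}).\]
Restricting the integral to $\mc X_{\chi'}$ changes it by $O(XL^2z^{-4})$. By Lemma~\ref{tw} for $\phi=\rho\chi\bar{\chi'}$ and partial summation, the sum for $\Gamma^\sharp$ equals this restricted integral up to $O(X/z^2)$. This proves \eqref{bal}.

Form $\Theta$ from this $\delta_0$ and $\gamma=f$. Writing $\omega_{\mc Q}(v)$ for the number of prime factors of $v$ in $\mc Q$, we have
\[\sum_mf(m)\bar\Theta(m)=\sum_{w\in\mc W}\sum_{v\sim V_w}\mu^2(wv)\big(\omega_{\mc Q}(v)(\omega_{\mc Q}(v)-1)+O(e^{-K_0})\big).\]
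Counting the square-free multiples of $p_1p_2$, for distinct $p_1,p_2\in\mc Q$, shows that this has modulus $\gg x$ if $K_0$ is large. Lemma~\ref{shift} and \eqref{upper} give
\[1\ll\Delta(x)/\sqrt H+\sqrt H/L+L^{-1/3}.\]
Taking $H$ to be a small multiple of $L^2$, we obtain $\Delta(x)\gg L$. \qed

\section{Proof of Theorem \ref{thm1}}

\subsection{Local factors}\label{loc}
Let $\psi(n)=\chi(n)n^{it}$ have conductor $q_0$, and put $f_0(n)=f(n)n^{-it}$. Factor $\chi=\prod_p\chi_p$ into characters of prime power conductor, with $\chi_p=1$ for $p\nmid q_0$. For $n=p^jn'$ with $p\nmid n'$, define
\[\Phi_p(n)=f_0(p^j)\chi_p(n')\prod_{p'\ne p}\bar{\chi_{p'}}(p^j).\]
Then $f_0=\prod_p\Phi_p$. The function $\Phi_p$ has period $p^{2+v_p(q_0)}$ and modulus $1_{p^2\nmid n}$, and $\Phi_p(mn)=\Phi_p(m)\Phi_p(n)$ whenever $p^2\nmid mn$. For $p\nmid q_0$ we have simply $\Phi_p(n)=f\bar\psi(p^j)$.

\subsection{Choice of scale}
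Let $x=e^L$ be large. It suffices to bound $\max_{\xi\le20x}|M(\xi)|$ from below, since bounded $x$ are covered by $M(1)=1$. We may assume that this maximum is at most $L/\log L$. Proposition~\ref{pret} then provides $\psi$ with $\D(f,\psi;z,x)^2\le K_0$.

Let $u$ be a large fixed integer, with $x$ large in terms of $u$. The implied constants below do not depend on $u$. By the pigeonhole principle there is $X\in[x^{u^{-u}},x]$ with $\D(f,\psi;X^{1/u},X)^2\le K_0/u$. By Cauchy--Schwarz,
\begin{equation}\label{top}
\sum_{X^{1/u}<p\le X}\frac{|f(p)-\psi(p)|}p\ll u^{-1/3}.
\end{equation}
Proposition~\ref{pret} also applies at scale $X^{1/10}$, giving a twisted character with $|t'|\le X^{1/5}$. By \eqref{rep} at that scale, $|t|\le X^{1/4}$.

\subsection{Deleting terms}
Put $H=\lfloor\log X/(u\log\log X)\rfloor$. Choose a set $\mc H$ of at least $H/8$ square-free $h\le H$ whose values $f_0(h)$ lie in one quadrant. For the other $h\le H$, choose distinct primes $p_h\in(H,H^2]$ not dividing $q_0$. Put
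\[q_1=q_0^3\prod_{p\le H}p^2,\qquad q=q_1\prod_{h\notin\mc H}p_h^2,\]
so that $\log q\ll(\log X)/u$. Let $\mathbb E$ denote the average over $n\sim X/3$ with $q_1\mid n$ and $p_h^2\mid n+h$ for all $h\notin\mc H$. These $n$ form one class modulo $q$, and they satisfy
\[n^{-it}\sum_{h\le H}f(n+h)=\sum_{h\in\mc H}f_0(h)\phi(n+h)+O(1),\qquad\phi=\prod_{p\nmid q}\Phi_p.\]
Let $\Pi$ be the set of primes $p\le X^{1/u}$ not dividing $q$. We claim that for $h\in\mc H$,
\begin{equation}\label{mean}
\mathbb E\,\phi(n+h)=\mathfrak m+O(u^{-1/3}),\qquad\mathfrak m=\prod_{p\in\Pi}\Big(1-\frac1p\Big)\Big(1+\frac{f\bar\psi(p)}p\Big).
\end{equation}
Since $\sum_{H<p\le z}1/p\ll1$, we have $|\mathfrak m|\gg\exp(-\D(f,\psi;H,X)^2)\gg1$. For large $u$, the claim therefore gives an $n$ with $|M(n+H)-M(n)|\gg H$, which proves the theorem.

To prove \eqref{mean}, let $d(m)$ be the largest divisor of $m$ composed of primes in $\Pi$. For $d\le X^{1/4}$ composed of such primes, the fundamental lemma of the sieve \cite[Lemma 6.3]{IK} gives
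\[\mathbb E\,1_{d(n+h)=d}=(1+O(1/u))\,\frac1d\prod_{p\in\Pi}\Big(1-\frac1p\Big).\]
The main terms, taken over all such $d$ of any size, form a probability distribution under which $\log d$ has mean $O((\log X)/u)$. So the $d>X^{1/4}$ have mass $O(1/u)$, and $\mathbb E\,\phi(d(n+h))=\mathfrak m+O(1/u)$.

It remains to account for the primes $p>X^{1/u}$. The proportion of $n$ with $p^2\mid n+h$ for such a prime is $o(1)$. The primes $p\le X/q$ change the mean by $O(u^{-1/3})$, by \eqref{top}. Finally, $(n+h)/h$ lies in a reduced class modulo $q/h$, and $q/h$ has the same prime factors as $q$. If $p>X/q$ divides $n+h$, then $n+h=hmp$ with $m\le q$ and $(m,q)=1$. By the Brun--Titchmarsh inequality, the proportion of such $n$ is
\[\ll\frac q{\varphi(q)\log X}\sum_{\substack{m\le q\\(m,q)=1}}\frac1m\ll\frac{\log q}{\log X}\ll\frac1u.\]
This proves \eqref{mean}. \qed

\section{Proof of Theorem \ref{thm2}}
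Suppose that the theorem fails for $g$, with $c$ small. Then $\Delta(x)\le c_0\log x$ for all large $x$. From now on, implied constants may depend on $g$.

Apply Proposition~\ref{pret} with $\log x=L=2^j$. By \eqref{rep}, the resulting characters $\chi_j$ are eventually equal to a fixed $\chi$, and $t_{j+1}-t_j\ll2^{-j}$. Put $t=\lim t_j$ and $\psi(n)=\chi(n)n^{it}$, and write $\D(X,X')=\D(f,\psi;X,X')$. Since $t-t_j\ll2^{-j}$, we obtain
\begin{equation}\label{glob}
\D(\log X,X)\ll1\qquad(X\ge3).
\end{equation}
We keep the notation of Subsection~\ref{loc}.

\subsection{Pretentiousness with a power saving}

\begin{lemma}[Large primes control small primes]\label{boot}
For large $L$, put
\[\vartheta=L^{-1/3}+\sum_{y<p\le e^{3L}}\frac{|f(p)-\psi(p)|}p.\]
Then $\min(1,\D(z,y)^2)\ll\vartheta^{1/16}$.
\end{lemma}

\begin{proof}
We may assume $\vartheta\le1$. For $X\in\{z,y\}$, put $f_X(n)=n^{it}\prod_{p\le X}\Phi_p(n)$. This multiplicative function agrees with $f$ on powers of primes up to $X$, and with $\psi$ on the other prime powers. Let $F=f-f_y$.

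We first choose $x$. Each $n\le20x$ in $\mc E$ has the form $s$, $sp$ or $spp'$, with $s$ being $z$-smooth and $p,p'>x^{1/2}/Y$. In the first case $F(n)=0$. The third case contributes $O(\log z\log Y/L)=O(L^{-1/3})$ to the quantity $\theta$ of Lemma~\ref{shift}. In the second case $|F(n)|\le|f(p)-\psi(p)|$, and $\sum_s1/(s\,r(s))\ll1$. So the mean of $\theta$ over $\log x\in[L,2L]$ is $O(\vartheta)$. Fix $x$ with $\theta\ll\vartheta$.

Put
\[\mathfrak m=\prod_{z<p\le y}\Big(1-\frac1p\Big)\Big(1+\frac{f\bar\psi(p)}p\Big),\qquad\delta_0=\rho\cdot(f_y-\mathfrak m\psi).\]
Lemma~\ref{tw} gives \eqref{bal}, because the two main terms cancel. Form $\Theta$ with $\gamma=f_y$; here $\delta=f_y-\mathfrak mf_z$. We compute $\sum_mf_y(m+h)\bar\Theta(m)$ for $|h|\le L^3$.

For fixed $w$, and up to a negligible error, $f_y(wv+h)\bar{f_y}(w)\bar\delta(v)$ is a linear combination of two products $\prod_{p\le y}(1+\epsilon_p(v))$. Each factor is $1$-bounded and has period $p^{2+v_p(q_0)}$. Apart from the $O(1)$ primes dividing $q_0w$, each $\epsilon_p$ is supported on at most two classes modulo $p$.

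For square-free $y$-smooth $d$ put $\epsilon_d=\prod_{p\mid d}\epsilon_p$, and let $X_0=x^{1/100}$. Expand the product in increasing order of the primes, stopping as soon as $d>X_0$. This gives
\[\prod_{p\le y}(1+\epsilon_p)=\sum_{d\le X_0}\epsilon_d+O\Big(\sum_{X_0<d\le X_0y}|\epsilon_d|\Big).\]
Each $\epsilon_d$ has period $O(d^2)$, so its mean over $v\sim V_w$ may be replaced by its complete mean $\mathbb E\epsilon_d$, and likewise for $|\epsilon_d|$. By Rankin's trick, $\sum_{d>X_0}\mathbb E|\epsilon_d|\ll X_0^{-1/\log y}L^{O(1)}\ll1/z$. The mean of the product is thus the product of the local means, up to $O(1/z)$. Hence the mean of $f_y(wv+h)\bar{f_y}(w)\bar\delta(v)$ over $v\sim V_w$ is
\[\prod_{p\le z}\mathbb E\big[\Phi_p(wv+h)\bar\Phi_p(w)\bar\Phi_p(v)\big]\cdot\Big(\prod_{z<p\le y}\mathbb E\big[\Phi_p(wv+h)\bar\Phi_p(v)\big]-|\mathfrak m|^2\Big)+O(1/z).\]

If $h\ne0$, a prime $p>z$ cannot divide both $v$ and $wv+h$. Its local mean is then $|\mathbb E\Phi_p|^2+O(p^{-2})$, so the whole expression is $O(1/z)$. If $h=0$, the first product is $\prod_{p\le z}\mathbb E1_{p^2\nmid wv}\gg1$, and the bracket is $1-\exp(-2\D(z,y)^2)+O(1/z)$. It follows that
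\[x\min(1,\D(z,y)^2)\ll\Big|\sum_nf_y(n)\bar\Psi(n)\Big|+x/L.\]
Also $\sum_{n\le20x}|F(n)|\ll\vartheta x$, so $\sum F\bar\Theta\ll\vartheta^{1/2}x$. Writing $f_y=f-F$ and using \eqref{upper} and Lemma~\ref{shift}, we obtain
\[\min(1,\D(z,y)^2)\ll L/\sqrt H+\vartheta^{1/8}\sqrt H/L+\vartheta^{1/2}.\]
Now take $H=L^2\vartheta^{-1/8}$.
\end{proof}

We apply Lemma~\ref{boot} twice, using the bound
\[\vartheta\ll L^{-1/3}+(\log\log L)^{1/2}\,\D(y,e^{3L}).\]
Let $Z$ be large and put $L_1=Z^{1/C_2}$. Consider the values $L=L_1(\log L_1)^{-3j}$ in $[L_1^{1/2},L_1]$. There are $(\log Z)^{1-o(1)}$ of them, and their ranges $(y,e^{3L}]$ are disjoint. By \eqref{glob} with $X=e^{3L_1}$, one of them has $\vartheta\le(\log Z)^{-1/2+o(1)}$. For this value $z\le Z$ and $y\ge\exp(L_1^{1/3})$, so the lemma gives
\[\D\big(Z,\exp(Z^{1/(3C_2)})\big)^2\ll(\log Z)^{-1/40}.\]
Now let $L$ be any large number, and use this with $Z=y$. We get $\vartheta\ll L^{-1/100}$, and so $\D(z,2z)^2\ll L^{-1/1600}$. This is a fixed negative power of $z$. Since $z$ is arbitrary, there is $c_1\in(0,1/4)$ with
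\begin{equation}\label{power}
\sum_p\frac{|f(p)-\psi(p)|}{p^{1-c_1}}<\infty.
\end{equation}

\subsection{Finishing the proof}
Write $f_0=\chi*g_0$. Then $g_0(p)=f_0(p)-\chi(p)$, $g_0(p^2)=-f_0(p)\chi(p)$, and $g_0(p^j)=0$ for $j\ge3$. By \eqref{power}, $\sum_d|g_0(d)|d^{c_1-1}<\infty$.

Let $x$ be a large integer. For primes $p\le x^{c_1/5}$ not dividing $q_0$, put $\alpha_p=1/(q_0p^2)$. Since $\chi$ is primitive, the mean of $\chi(n)e(dn\alpha_p)$ over a period is $\bar\chi(d/p^2)\tau(\chi)/q_0$ if $p^2\mid d$, and is $0$ otherwise. Here $\tau(\chi)$ is the Gauss sum. Therefore
\[\sum_{n\le x}f_0(n)e(n\alpha_p)=x\,\frac{\tau(\chi)g_0(p^2)}{q_0p^2}\prod_{p'\nmid pq_0}\Big(1-\frac1{p'}\Big)\Big(1+\frac{f\bar\psi(p')}{p'}\Big)+O(p^2x^{1-c_1}).\]
The product converges absolutely and has no zero factor, so the sum has modulus $\gg x\alpha_p$.

Put $M_0(\xi)=\sum_{n\le\xi}f_0(n)$. Partial summation and our assumption give $|M_0(\xi)|\le|M(\xi)|+O(\log^2\xi)$. Hence $\sum_{n\le x}|M_0(n)|^2\ll x\log^4x$, and in particular $M_0(x)=o(x\alpha_p)$. Summing by parts now gives $|\sum_{n<x}M_0(n)e(n\alpha_p)|\gg x$. The points $\alpha_p$ are $1/x$-separated, so the large sieve yields
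\[x^2\pi(x^{c_1/5})\ll x\sum_{n<x}|M_0(n)|^2\ll x^2\log^4x.\]
This is false for large $x$, and Theorem~\ref{thm2} follows. \qed

\end{document}
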